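\documentclass[a4paper,10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}{\bar\rho}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\allowdisplaybreaks

\title[A fluid phase for the repulsive log gas]{A fluid phase for the repulsive log gas in any dimension}
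\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the repulsive log gas at the temperature scale of random matrix theory, where the pair weight is $|x-y|^\Gamma$ with $\Gamma$ independent of the number of particles $N$. In every dimension and for every $0<\Gamma\le2$, we prove that the microscopic free energy has a unique minimiser. This point process is isotropic and mixing, and it is the local limit of the gas on the sphere. We also prove two inequalities valid for every $N$ and for base measures with no regularity: entropy factorises as it does for independent particles and, if $\Gamma<2$, smooth linear statistics have sub-Gaussian fluctuations of order one at all scales. The proofs use the fact that $|x-y|^\Gamma$ has a single positive eigenvalue, which connects the log gas to the theory of Lorentzian polynomials.
\end{abstract}
\maketitle
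\tableofcontents

\section{Introduction}

The purpose of this article is to describe the repulsive log gas, in arbitrary dimension, at temperatures far below the mean-field scale. Let $\Omega$ be the unit sphere $\Sp^d\subset\R^{d+1}$ or a compact subset of $\R^d$, let $W(x,y)=-\log|x-y|$, and let $\br$ be a bounded probability density on $\Omega$. For $x=(x_1,\dots,x_N)\in\Omega^N$, set
\[
\eta^N_x=N^{-\frac12}\Big(\sum_{i=1}^N\delta_{x_i}-N\br\Big),\qquad
\mathring I_W[\eta]=\frac12\iint_{\neq}W\dd\eta\dd\eta ,
\]
where $\iint_{\neq}$ denotes integration off the diagonal. We study the modulated Gibbs measure and its partition function,
\begin{equation}\label{eq:Q}
\dd\Q_{N,\beta}=\frac{e^{-\beta\mathring I_W[\eta^N_x]}}{Z_{N,\beta}}\dd\br^{\otimes N},\qquad
Z_{N,\beta}=\int e^{-\beta\mathring I_W[\eta^N_x]}\dd\br^{\otimes N}.
\end{equation}
This is the invariant law of $N$ diffusions with interaction $W/N$ at temperature $1/\beta$, in the confining potential for which $\br$ is the mean-field equilibrium. It is also the reference measure of the modulated free energy method \cite{BJW,RS}.

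For fixed $\beta$ the picture is now precise. Delgadino and Gvalani \cite{DG} proved that $Z_{N,\beta}$ is bounded uniformly in $N$ in every dimension, so the gas stays at bounded relative entropy from independent particles. Its limit was then identified as a Carleman--Fredholm determinant, and the result was extended to Riesz kernels \cite{DGR,WZ}.

The situation changes when $\beta=\Gamma N$ with $\Gamma>0$ fixed. The density of $\Q_{N,\beta}$ then contains the factor $\prod_{i<j}|x_i-x_j|^\Gamma$, and neighbouring particles interact with strength of order one. The basic questions are whether the gas has a limit at the interparticle scale, whether this limit depends on $\br$, and whether it has long-range order. We refer to \cite{Lewin} for a survey.

In dimension one the limit is the Sine process \cite{KS,VV}, which is the unique minimiser of a free energy \cite{EHL}. In dimension two, Boursier and Lebl\'e \cite{BL} recently proved the existence of the limit and exponential decay of correlations for $\Gamma\le2$. We know of no published counterpart for $d\ge3$. There the gas has no matrix model and no complex structure, and it falls outside the range of the variational theory of Lebl\'e and Serfaty \cite{LS}. Our main result answers the three questions in every dimension (see Theorem~\ref{thm:main} for the full statement).

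\begin{theorem}\label{thm:intro}
Let $d\ge1$ and $0<\Gamma\le2$. The microscopic free energy of the log gas in $\R^d$ has a unique minimiser $P_\Gamma$, which is isotropic and mixing. If $\br$ is uniform on $\Sp^d$, the gas $\Q_{N,\Gamma N}$, magnified around any point, converges in law to $P_\Gamma$. For every positive $C^1$ density $\br$ on $\Sp^d$, the spatially averaged local statistics converge to those of $P_\Gamma$, and
\begin{equation}\label{eq:expansion}
\log Z_{N,\Gamma N}=\frac{\Gamma}{2d}N\log N+N\Big(\frac{\Gamma}{2d}\int\br\log\br-f_d(\Gamma)\Big)+o(N),
\end{equation}
where $f_d$ is continuously differentiable on $(0,2)$.
\end{theorem}

Thus the log gas has neither crystalline order nor coexistence of phases for $\Gamma\le 2$. The range is explicit and does not shrink with the dimension. We prove nothing about uniqueness for $\Gamma>2$. We show that correlations are square integrable but give no pointwise rate, so for $d=2$ the decay proved in \cite{BL} is stronger.

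\subsection{Two inequalities for an arbitrary base measure}
Theorem~\ref{thm:intro} rests on estimates at finite $N$ that hold in the whole range $0<\beta\le2N$. The first, Theorem~\ref{thm:entropy}, says that for every exchangeable law $\nu$ the $k$-particle marginals satisfy
\[
\cH\big(\nu^{(k)}\,|\,\Q_{N,\beta}^{(k)}\big)\le\frac kN\,\cH(\nu\,|\,\Q_{N,\beta}),
\]
where $\cH$ is the relative entropy. The constant is that of independent particles.

The second, Theorem~\ref{thm:fluct}, requires $\Gamma<2$. It says that $\sum_iu((x_i-x_0)/L)$ is sub-Gaussian with variance at most $C(u)/(\Gamma(2-\Gamma))$, for every $N$, $x_0$ and $L$. The constant does not depend on the external potential, which need not have any regularity. The estimate therefore holds at edges, at critical points and for disconnected supports.

The closest earlier results are planar and come from complex analysis. Berman \cite{Berman} proved a sub-Gaussian inequality for $\Gamma\le2$, with the sharp constant and an error term that depends on the potential. Chafa\"i \cite{Chafai} proved a sharp Poincar\'e inequality for the Ginibre ensemble.

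\subsection{Method of proof}
The $H$-stability of $W$, on which \cite{DG} relies, has a multiplicative counterpart. By a theorem of Schoenberg \cite{Schoenberg}, the Boltzmann factor $|x-y|^\Gamma$ is conditionally negative definite for $\Gamma\le2$, in every dimension. As a quadratic form it then has a single positive direction. For two particles this gives
\begin{equation}\label{eq:cov}
\Cov\big(u(x_1),u(x_2)\big)\le0\qquad\text{for every bounded }u,
\end{equation}
whatever the base measure. Conditioning on a particle only changes the base measure, so \eqref{eq:cov} extends by induction to every $N$. This gives the entropy inequality. To obtain the fluctuation bound, we apply \eqref{eq:cov} to an enlarged system with two auxiliary states, which represent smeared charges.

For the infinite-volume limit, we show that any minimiser of the free energy yields an $N$-particle law at relative entropy $o(N)$ from $\Q_{N,\Gamma N}$. By Theorem~\ref{thm:entropy}, such a law has the same averaged local statistics as $\Q_{N,\Gamma N}$, so there is only one minimiser. The principle that Gaussian concentration forces uniqueness appears, for lattice systems, in \cite{CR}. The variational scheme follows \cite{LS}. In place of their screening procedure we use independent blocks with the exact mean density, as in \cite{LLS}.

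\subsection{Lorentzian polynomials}
For a base measure $\mu$, the integral of $\prod_{i<j}|x_i-x_j|^\Gamma$ against $\mu^{\otimes N}$ is a homogeneous polynomial in $\mu$. Inequality \eqref{eq:cov} says that this polynomial is Lorentzian, or strongly log-concave, in the sense of \cite{ALOV,BH}. The induction is the trickle-down argument of Oppenheim \cite{Opp}, and the passage to entropy is due to Cryan, Guo and Mousa \cite{CGM}. We include both proofs, since they are short and we need them in the continuum.

For $d\le2$, the Lorentzian property also follows from the Vandermonde determinant and the results of \cite{ALOV} on powers of coefficients. For short-range potentials $\phi$, positive definiteness of $1-e^{-\phi}$ was used in \cite{KKO} to prove a spectral gap for birth-and-death dynamics. What we add is the application of this structure to the log gas in all dimensions, the fluctuation bound, and the consequences for the thermodynamic limit.

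\section{Assumptions and main results}\label{sec:results}

We begin with the results at finite $N$. Let $E$ be a Polish space, $\mu$ a nonzero finite measure on $E$, and $w:E^2\to[0,\infty)$ a bounded, measurable, symmetric kernel. For finite signed measures $a,b$ we write
\[
\langle a,b\rangle=\iint w\dd a\dd b,\qquad w_a(x)=\int w(x,y)\dd a(y).
\]

\begin{assumption}\label{ass}
The pair $(w,\mu)$ has the following properties.
\begin{enumerate}
\item Non-degeneracy: $w>0$ holds $\mu\otimes\mu$-almost everywhere.
\item Hyperbolicity: if $\langle a,a\rangle>0$, then $\langle a,b\rangle^2\ge\langle a,a\rangle\langle b,b\rangle$ for all $b$.
\end{enumerate}
\end{assumption}

Let $\PP_{N,\mu}$ be the probability measure on $E^N$ proportional to $\prod_{i<j}w(x_i,x_j)\dd\mu^{\otimes N}$.

\begin{remark}\label{rem:log}
By Lemma~\ref{lem:hyp}, Assumption~\ref{ass} holds for $w=|x-y|^\Gamma$, $0<\Gamma\le2$, and any non-atomic $\mu$ on a compact set $E\subset\R^D$. Taking $\Gamma=\beta/N$ and $\mu=e^{\beta W\star\br}\br$, where $W\star\br=\int W(\cdot,y)\br(y)\dd y$, gives $\PP_{N,\mu}=\Q_{N,\beta}$.
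\end{remark}

\begin{theorem}\label{thm:entropy}
Suppose that Assumption~\ref{ass} holds, and write $\PP=\PP_{N,\mu}$. For every symmetric probability measure $\nu$ on $E^N$ and every $1\le k\le N$,
\begin{equation}\label{eq:marg}
\cH(\nu^{(k)}|\PP^{(k)})\le\frac kN\,\cH(\nu|\PP).
\end{equation}
Let $G$ be bounded and symmetric, and let $\Var_i$ be the variance conditional on all particles except $x_i$. Then
\begin{equation}\label{eq:poinc}
\Var G\le\sum_{i=1}^N\E\Var_iG .
\end{equation}
If moving one particle changes $G$ by at most $c$, then for all $t\in\R$
\begin{equation}\label{eq:conc}
\log\E e^{t(G-\E G)}\le\frac{Nc^2t^2}{8},\qquad
|\E_\nu G-\E G|\le c\sqrt{\tfrac N2\cH(\nu|\PP)} .
\end{equation}
\end{theorem}

The case $k=N-1$ of \eqref{eq:marg} shows that each step of the Gibbs sampler for unlabelled particles contracts relative entropy by the factor $1-1/N$.

\begin{theorem}\label{thm:fluct}
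Let $w=|x-y|^\Gamma$ with $0<\Gamma<2$, and let $\mu$ be a nonzero, finite, non-atomic measure with compact support in $\R^D$. Let $u\in C_c^\infty(B_1)$, $x_0\in\R^D$, $L>0$, and $U=\sum_iu((x_i-x_0)/L)$. Under $\PP_{N,\mu}$, for all $t\in\R$,
\[
\log\E e^{t(U-\E U)}\le\frac{C_D\,t^2}{\Gamma(2-\Gamma)}\,\|u\|^2_{H^{(D+\Gamma)/2}},
\]
where $C_D$ depends only on $D$.
\end{theorem}

\begin{remark}
The bound $\Gamma\le2$ is sharp in Theorem~\ref{thm:entropy}. On the vertices of a unit square, the alternating vector is an eigenvector of $w$ with eigenvalue $2^{\Gamma/2}-2$. For $\Gamma>2$, $N=2$ and $\mu$ concentrated near these vertices, \eqref{eq:cov} fails, and hence so does the linearisation of \eqref{eq:marg}.
\end{remark}

\begin{remark}
Unlike a determinantal process, the log gas in $\R^3$ can have positive pair correlations. Take $N=3$ and $\Gamma=2$. Let $\mu$ be uniform on the unit sphere, with two very small extra masses, one near the origin and one far away. The ratio of the two-point function to the product of the one-point functions at these two places is close to $32/27$.
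\end{remark}

We now define the free energy in infinite volume. Configurations $\omega$ are locally finite counting measures on $\R^d$, with the vague topology, and $\tau_z$ denotes translation. A function of $\omega$ is local if it depends only on the points in some ball. Let $\mathcal S$ be the set of stationary point processes of intensity one, $\Pi\in\mathcal S$ the Poisson process, and $\Lambda_L$ the centred open cube of side $L$. The specific relative entropy of $P\in\mathcal S$ is
\[
\mathsf h(P)=\lim_{L\to\infty}L^{-d}\,\cH(P^{\Lambda_L}|\Pi^{\Lambda_L})=\sup_{L>0}L^{-d}\,\cH(P^{\Lambda_L}|\Pi^{\Lambda_L}),
\]
where the superscript denotes restriction. The second equality and the rotation invariance of $\mathsf h$ are standard consequences of superadditivity (see \cite{GZ}). As a supremum of relative entropies, $\mathsf h$ is convex and lower semicontinuous.

Fix a smooth radial function $\chi\ge0$ on $\R^{d+1}$, supported in $B_{1/2}$, with $\int\chi^2=1$. Then $\kappa=\chi*\chi$ is nonnegative, positive definite and supported in $B_1$, and $\kappa(0)=1$. Set
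\[
g_\ell(z)=\int_0^\ell\kappa(z/t)\frac{\dd t}t,\qquad R(z)=\int_1^\infty\big(\kappa(z/t)-1\big)\frac{\dd t}t .
\]
The function $R$ is smooth and radial. A change of variables gives a constant $c_\kappa$ such that
\begin{equation}\label{eq:split}
-\log|z|=g_\ell(z)+R(z/\ell)-\log\ell-c_\kappa\qquad\text{for all }\ell>0 .
\end{equation}
We regard $\R^d$ as a subspace of $\R^{d+1}$. For $P\in\mathcal S$, let $\alpha_P$ be the reduced second factorial moment measure, that is, the mean distribution of the other points seen from a typical point. Define
\[
\cW_M(P)=\frac12\Big(\int g_M\dd\alpha_P-\int_{\R^d}g_M\dd z+\log M+c_\kappa\Big).
\]
If $\alpha_P$ is not locally finite, this is infinite for every $M$. Otherwise the covariance measure $C_P=\delta_0+\alpha_P-\dd z$ is positive definite, and
\begin{equation}\label{eq:st}
\cW_{M'}(P)=\cW_M(P)+\frac12\int_M^{M'}s_t\frac{\dd t}t,\qquad s_t:=\int\kappa(z/t)\dd C_P(z)\ge0 .
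\end{equation}
The energy and the free energy of $P$ are
\[
\cW(P)=\lim_{M\to\infty}\cW_M(P),\qquad\cF_\Gamma(P)=\mathsf h(P)+\Gamma\,\cW(P),
\]
and we set $f_d(\Gamma)=\inf_{\mathcal S}\cF_\Gamma$. The functional $\cW$ is bounded below, and it is lower semicontinuous because each $\cW_M$ is. If $\alpha_P=(1+h)\dd z$ with $h$ rapidly decaying and $\int h=-1$, then $\cW(P)=-\frac12\int h\log|z|$, the usual energy per particle.

Finally, let $\br$ be a positive $C^1$ probability density on $\Sp^d$. A frame is a pair $e=(x,O)$, where $x\in\Sp^d$ and $O$ is a linear isometry from $\R^d$ onto the tangent space at $x$. Frames carry the probability measure $\mathsf m=\br(x)\dd x\dd O$, with $O$ uniform. For $y$ in the hemisphere centred at $x$, put
\[
\theta_ey=(N\br(x))^{1/d}\,O^{\mathsf T}y\in\R^d .
\]
For $\omega=\sum_i\delta_{x_i}$, let $\theta_e\omega$ be the image of the points in that hemisphere.

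\begin{theorem}\label{thm:main}
Let $d\ge1$ and $0<\Gamma\le2$.
\begin{enumerate}
\item[(a)] The functional $\cF_\Gamma$ has a unique minimiser $P_\Gamma$ in $\mathcal S$. It is isotropic and mixing. For every bounded continuous local $F$, the function $z\mapsto\Cov_{P_\Gamma}(F,F\circ\tau_z)$ is in $L^2(\R^d)$. Moreover, $f_d\in C^1(0,2)$.
\item[(b)] The expansion \eqref{eq:expansion} holds. For $F$ as in (a), $\phi\in C(\Sp^d)$ and $\eps>0$, there is $c>0$ such that for large $N$
\[
\Q_{N,\Gamma N}\Big(\Big|\int\phi(x)\big(F(\theta_e\omega)-\E_{P_\Gamma}F\big)\dd\mathsf m(e)\Big|>\eps\Big)\le e^{-cN}.
\]
\item[(c)] If $\br$ is uniform, then for every frame $e$ the law of $\theta_e\omega$ under $\Q_{N,\Gamma N}$ converges to $P_\Gamma$.
\item[(d)] If $\Gamma<2$, then $\sup_{L>0}\Var_{P_\Gamma}\int u(z/L)\dd\omega(z)<\infty$ for every $u\in C_c^\infty(\R^d)$. If in addition $d\ge2$, then $\Var_{P_\Gamma}\omega(\Lambda_L)\le CL^{d-1}$.
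\end{enumerate}
\end{theorem}

\section{Proof of Theorems~\ref{thm:entropy} and~\ref{thm:fluct}}

Under $\PP_{N,\mu}$, the conditional law of the other particles given $x_N=y$ is $\PP_{N-1,\,w(\cdot,y)\mu}$. For almost every $y$, the measure $w(\cdot,y)\mu$ is equivalent to $\mu$, so Assumption~\ref{ass} is preserved. We use this repeatedly.

\begin{lemma}[Correlation inequality]\label{lem:corr}
Suppose that Assumption~\ref{ass} holds and $N\ge2$. For every bounded $u$, we have $\E[u(x_1)u(x_2)]\le(\E u(x_1))^2$ under $\PP_{N,\mu}$.
\end{lemma}

\begin{proof}
We use induction on $N$, for all base measures at once. For $N=2$, hyperbolicity gives
\[
\E[u(x_1)u(x_2)]=\frac{\langle u\mu,u\mu\rangle}{\langle\mu,\mu\rangle}\le\frac{\langle u\mu,\mu\rangle^2}{\langle\mu,\mu\rangle^2}=(\E u(x_1))^2 .
\]
Let $N\ge3$ and define $Tu(y)=\E[u(x_1)\,|\,x_2=y]$. By exchangeability, $T$ is a self-adjoint contraction on $L^2(\PP^{(1)})$. The induction hypothesis, applied conditionally on $x_3$, gives
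\[
\E[u(x_1)u(x_2)\,|\,x_3]\le(Tu(x_3))^2 .
\]
Taking expectations, we find $T\le T^2$. The spectrum of $T$ therefore lies in $[-1,0]\cup\{1\}$, and $T$ is bounded above by the projection onto $\ker(T-1)$.

If $Tu=u$, then $\E(u(x_1)-u(x_2))^2=0$. Since $\PP^{(2)}$ is equivalent to $\mu\otimes\mu$, this forces $u$ to be constant. So $T$ is bounded above by the projection onto constants, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
We may assume that $N\ge2$ and $\cH(\nu|\PP)<\infty$. Put $h_k=\cH(\nu^{(k)}|\PP^{(k)})$ and $h_0=0$. For bounded $g$, the Donsker--Varadhan inequality and Lemma~\ref{lem:corr} give
\[
h_2\ge2\int g\dd\nu^{(1)}-\log\E\big[e^{g(x_1)}e^{g(x_2)}\big]\ge2\Big(\int g\dd\nu^{(1)}-\log\E e^{g(x_1)}\Big).
\]
Taking the supremum over $g$ yields $h_2\ge2h_1$.

Now let $k\le N-2$. Apply this inequality to the conditional laws of $\nu$ and $\PP$ given $x_1,\dots,x_k$, and integrate against $\nu^{(k)}$. By the chain rule,
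\[
h_{k+2}-h_k\ge2(h_{k+1}-h_k).
\]
So $k\mapsto h_k$ is convex and vanishes at $0$, which proves \eqref{eq:marg}.

The case $k=N-1$ reads $h_N\le N(h_N-h_{N-1})$. Equivalently, for symmetric $f\ge0$,
\begin{equation}\label{eq:factor}
\Ent f\le\sum_{i=1}^N\E\Ent_if ,
\end{equation}
where $\Ent f=\E f\log f-\E f\log\E f$ and $\Ent_i$ is its conditional version. Taking $f=1+\eps G$ and letting $\eps\to0$ gives \eqref{eq:poinc}.

For \eqref{eq:conc} we use Herbst's argument \cite[Chapter 6]{BLM}. Let $\psi_i(t)=\log\E_ie^{tG}$. Then $\psi_i''\le c^2/4$, so
\[
\frac{\Ent_ie^{tG}}{\E_ie^{tG}}=\int_0^ts\,\psi_i''(s)\dd s\le\frac{c^2t^2}8 .
\]
By \eqref{eq:factor}, the function $\psi(t)=\log\E e^{tG}$ satisfies $(\psi(t)/t)'\le Nc^2/8$. Integration gives the first bound in \eqref{eq:conc}. The second follows from the Donsker--Varadhan inequality by optimising in $t$.
\end{proof}

For the rest of this section, $w$ and $\mu$ are as in Theorem~\ref{thm:fluct}, and $E$ is the support of $\mu$. We extend $\langle\cdot,\cdot\rangle$ to signed measures on $\R^D$ whose total variation has a finite moment of order $\Gamma$. By Lemma~\ref{lem:hyp}, the extension is still hyperbolic. The next lemma is the step that produces a bound independent of $N$.

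\begin{lemma}\label{lem:AF}
Let $a,b$ be two such measures. Suppose that $w_a,w_b>0$ on $E$ and that $\langle a,a\rangle$, $\langle a,b\rangle$, $\langle b,b\rangle$ are positive. Then $X=\prod_{i=1}^N(w_b/w_a)(x_i)$ satisfies, under $\PP_{N,\mu}$,
\[
\frac{\E X^2}{(\E X)^2}\le\frac{\langle a,b\rangle^2}{\langle a,a\rangle\langle b,b\rangle}.
\]
\end{lemma}

\begin{proof}
Add two isolated states, labelled $a$ and $b$, to $E$. Extend the kernel by $w(p,x)=w_p(x)$ and $w(p,q)=\langle p,q\rangle$ for $p,q\in\{a,b\}$ and $x\in E$. A signed measure on the enlarged space determines a signed measure on $\R^D$ in a linear way that preserves the bilinear form. Hence the extended kernel is hyperbolic. It satisfies Assumption~\ref{ass} with the base measure
\[
\mu_t=w_a^{-2}\mu+t\delta_{\{a\}}+t\delta_{\{b\}},\qquad t>0,
\]
where $\delta_{\{p\}}$ is the unit mass at the state $p$.

Consider $N+2$ particles with this base measure, and let $M_{pq}$ be the probability that $x_1=p$ and $x_2=q$. Lemma~\ref{lem:corr}, applied to functions supported on the two new states, bounds the $2\times2$ matrix $M$ above by a matrix of rank one. So $M$ is not positive definite. As its diagonal is positive, $M_{ab}^2\ge M_{aa}M_{bb}$.

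Up to a factor independent of $p$ and $q$,
\[
M_{pq}=\langle p,q\rangle\int\prod_{i=1}^Nw(p,y_i)w(q,y_i)\prod_{i<j}w(y_i,y_j)\dd\mu_t^{\otimes N}(y).
\]
As $t\to0$, the entries $M_{aa}$, $M_{ab}$, $M_{bb}$ become proportional to $\langle a,a\rangle$, $\langle a,b\rangle\E X$, $\langle b,b\rangle\E X^2$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fluct}]
A similarity of $\R^D$ maps $\PP_{N,\mu}$ to the gas whose base measure is the image of $\mu$. We may therefore take $x_0=0$ and $L=1$. The second derivative of $\log\E e^{tU}$ is the variance of $U$ under $\PP_{N,e^{tu}\mu}$. It thus suffices to bound $\Var U$ uniformly in $\mu$.

Fix a smooth probability density $a$ supported in $B_1$. Then $w_a$ is positive and smooth. Its derivatives on $B_2$ are bounded, and $\langle a,a\rangle$ is bounded below, uniformly in $\Gamma\in(0,2)$. Lemma~\ref{lem:hyp} provides a signed measure $m$ with $w_m=uw_a$ and
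\[
-\langle m,m\rangle\le\frac{C}{\Gamma(2-\Gamma)}\|uw_a\|^2_{H^{(D+\Gamma)/2}}\le\frac{C}{\Gamma(2-\Gamma)}\|u\|^2_{H^{(D+\Gamma)/2}} .
\]
Set $\bar u=\langle a,m\rangle/\langle a,a\rangle$. Since $\langle a,m\rangle=\int uw_a\dd a$, we have $|\bar u|\le C\|u\|_{L^2}$.

Let $m_0=m-\bar ua$ and $b=a+\eps m_0$, so that $\langle a,m_0\rangle=0$. For small $\eps$, Lemma~\ref{lem:AF} applies, with $X=\prod_i(1+\eps(u(x_i)-\bar u))$. It gives
\[
1+\eps^2\Var U+O(\eps^3)=\frac{\E X^2}{(\E X)^2}\le\frac{\langle a,a\rangle}{\langle a,a\rangle+\eps^2\langle m_0,m_0\rangle}.
\]
Letting $\eps\to0$ at fixed $N$, we conclude that
\[
\Var U\le-\frac{\langle m_0,m_0\rangle}{\langle a,a\rangle}=\bar u^2-\frac{\langle m,m\rangle}{\langle a,a\rangle}.\qedhere
\]
\end{proof}

\section{Application to the Gibbs measure}

In this section we prove Theorem~\ref{thm:main}. Write $\Q_N=\Q_{N,\Gamma N}$ and
\[
\cE_N=N\mathring I_W[\eta^N_x]=\frac12\iint_{\neq}W\dd(\omega-N\br)^{\otimes2}.
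\]
For a symmetric law $\nu$ on $(\Sp^d)^N$, set
\[
\cF^N(\nu)=\frac1N\cH(\nu|\br^{\otimes N})+\frac\Gamma N\E_\nu\cE_N+\frac\Gamma{2d}\int\br\log(N\br).
\]
By \eqref{eq:Q},
\begin{equation}\label{eq:gibbs}
\cF^N(\nu)=\cF^N(\Q_N)+\frac1N\cH(\nu|\Q_N),\qquad
\cF^N(\Q_N)=-\frac{\log Z_{N,\Gamma N}}N+\frac\Gamma{2d}\int\br\log(N\br).
\end{equation}
Let $\Pi_N$ be the Poisson process on $\Sp^d$ with intensity $N\br$. Viewing $\nu$ as a point process, Stirling's formula gives $\cH(\nu|\Pi_N)=\cH(\nu|\br^{\otimes N})+O(\log N)$.

We record two elementary facts. First, let $\omega$ consist of $n$ distinct points of $\Sp^d$, let $b\ge0$ be a bounded density of mass $n$, and put $\xi=\omega-b$. Since $\iint_{\neq}\dd\xi\dd\xi=-n$, formula \eqref{eq:split} gives
\begin{equation}\label{eq:energy}
\iint_{\neq}W\dd\xi\dd\xi=\iint_{\neq}g_\ell\dd\xi\dd\xi+\int_\ell^\infty\mathcal D_t(\xi)\frac{\dd t}t+n(\log\ell+c_\kappa),
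\end{equation}
where $\mathcal D_t(\xi)=\iint\kappa((x-y)/t)\dd\xi\dd\xi\ge0$. We have $g_\ell\ge0$ and $g_\ell*b\le C\ell^d\|b\|_\infty$. The choice $\ell=(2+\|b\|_\infty)^{-1/d}$ therefore shows that
\begin{equation}\label{eq:lower}
\iint_{\neq}W\dd\xi\dd\xi\ge-Cn\log(2+\|b\|_\infty).
\end{equation}
Second, for $\phi\in C(\Sp^d)$ and $\psi\in C_c(\R^d)$, a change of variables near $y$ gives
\begin{equation}\label{eq:cover}
N\int\phi(x)\psi(\theta_ey)\dd\mathsf m(e)\longrightarrow\phi(y)\int\psi\qquad\text{uniformly in }y\in\Sp^d .
\end{equation}

The next two lemmas hold for every $\Gamma>0$.

\begin{lemma}\label{lem:liminf}
Suppose that $\sup_N\cF^N(\nu_N)<\infty$. Then the laws of $(x,\theta_e\omega)$ under $\mathsf m\otimes\nu_N$ are tight. Any subsequential limit has the form $\br(x)\dd x\,P_x(\mathrm d\omega)$, where almost every $P_x$ is an isotropic element of $\mathcal S$. Along that subsequence,
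\[
\int\cF_\Gamma(P_x)\br(x)\dd x\le\liminf\cF^N(\nu_N).
\]
\end{lemma}

\begin{proof}
\emph{Compactness.} Put $\xi=\omega-N\br$ and apply \eqref{eq:energy} with $\ell=N^{-1/d}$. The hypothesis gives
\[
\E\sum_{i\ne j}g_\ell(x_i-x_j)+\E\int_\ell^\infty\mathcal D_t(\xi)\frac{\dd t}t\le CN .
\]
The first bound shows that the expected number of pairs at distance at most $c\ell$ is $O(N)$. Hence $(\theta_e\omega)(B_r)$ has a bounded second moment for each $r$. This gives tightness, and uniform integrability of the counts.

The second bound gives $\E\int_1^2\mathcal D_t(\omega/N-\br)\dd t\to0$. The Fourier transform of $\kappa$ on $\R^{d+1}$ is positive almost everywhere, so this quadratic form vanishes only at $0$. It is also weakly continuous on bounded sets of measures. Thus $\omega/N\to\br$ weakly in probability. Together with \eqref{eq:cover}, this shows that almost every $P_x$ has the Lebesgue measure as its intensity.

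Isotropy holds because $O$ is uniform. For stationarity, fix $z\in\R^d$ and let $e'$ be the parallel transport of $e$ along the geodesic with initial vector $(N\br(x))^{-1/d}Oz$. The map $e\mapsto e'$ tends to the identity in $C^1$, so it changes $\mathsf m$ by $o(1)$ in total variation. Moreover, $\theta_{e'}\circ\theta_e^{-1}$ converges locally uniformly to translation by $-z$. Almost every $P_x$ is therefore stationary.

\emph{Energy.} Fix $M$, and set $\ell=MN^{-1/d}$ and $M_x=M\br(x)^{1/d}$. Choose $0\le\psi\in C_c(\R^d)$ with $\int\psi=1$, and let $\eps>0$. The function $g_\ell(z)=g_1(z/\ell)$ decreases in $|z|$. By \eqref{eq:cover}, for large $N$,
\[
\frac1N\sum_{i\ne j}g_\ell(x_i-x_j)\ge(1-\eps)\int\sum_{\substack{z,z'\in\theta_e\omega\\ z\ne z'}}\psi(z)\,g_{(1-\eps)M_x}(z-z')\dd\mathsf m(e).
\]
With points counted according to multiplicity, the integrand is nonnegative and lower semicontinuous in $(x,\theta_e\omega)$. Letting $N\to\infty$ and then $\eps\to0$, we get
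\[
\liminf\frac1N\E\sum_{i\ne j}g_\ell(x_i-x_j)\ge\int\Big(\int g_{M_x}\dd\alpha_{P_x}\Big)\br(x)\dd x .
\]
Next, $g_\ell*(N\br)(y)\to\int_{\R^d}g_{M_y}$ uniformly in $y$. Since $\omega/N\to\br$, the two terms of $N^{-1}\iint_{\neq}g_\ell\dd\xi\dd\xi$ that involve the background converge together to $-\int(\int_{\R^d}g_{M_x})\br(x)\dd x$. Drop the term $\mathcal D_t\ge0$ from \eqref{eq:energy} and use $\log M=\log M_x-\frac1d\log\br(x)$. This gives
\[
\liminf\Big(\frac1N\E\cE_N+\frac1{2d}\int\br\log(N\br)\Big)\ge\int\cW_{M_x}(P_x)\br(x)\dd x .
\]
By monotone convergence as $M\to\infty$, we may replace $\cW_{M_x}$ by $\cW$.

\emph{Entropy.} Fix $L$. Partition $\Sp^d$ into finitely many ordered cells of diameter $o(N^{-1/d})$. Let $H_k$ be the mean relative entropy, with respect to $\Pi_N$, of the configuration in cell $k$ given the earlier cells. The cells are independent under $\Pi_N$. The chain rule and convexity therefore give
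\[
\sum_kH_k=\cH(\nu_N|\Pi_N),\qquad\cH(\nu_N^A|\Pi_N^A)\le\sum_{k\subset A}H_k
\]
for every union of cells $A$.

Let $A_e$ be the union of the cells that meet $\theta_e^{-1}\Lambda_L$. By \eqref{eq:cover}, for large $N$, each cell lies in $A_e$ for a set of frames of measure at most $(L+1)^d/N$. Hence
\[
\int\cH(\nu_N^{A_e}|\Pi_N^{A_e})\dd\mathsf m(e)\le\frac{(L+1)^d}N\cH(\nu_N|\Pi_N).
\]
The left-hand side dominates the relative entropy between the laws of $(x,(\theta_e\omega)|_{\Lambda_L})$ under $\mathsf m\otimes\nu_N$ and $\mathsf m\otimes\Pi_N$. The latter law converges to $\br\otimes\Pi^{\Lambda_L}$. By joint lower semicontinuity of relative entropy,
\[
\int\cH(P_x^{\Lambda_L}|\Pi^{\Lambda_L})\br(x)\dd x\le(L+1)^d\liminf\frac1N\cH(\nu_N|\br^{\otimes N}).
\]
Divide by $L^d$ and apply Fatou's lemma as $L\to\infty$. Adding the energy bound completes the proof.
\end{proof}

\begin{lemma}\label{lem:limsup}
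Let $P\in\mathcal S$ be isotropic with $\cF_\Gamma(P)<\infty$. There are symmetric laws $\nu_N$ with $\limsup\cF^N(\nu_N)\le\cF_\Gamma(P)$ such that, for every bounded continuous local $F$,
\begin{equation}\label{eq:trial}
\E_{\nu_N}\int F(\theta_e\omega)\dd\mathsf m(e)\longrightarrow\E_PF .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Construction.} Let $v(L)=L^{-d}\Var_P\omega(\Lambda_L)$. By Lemma~\ref{lem:block}, $\int_1^\infty v(L)\dd L/L<\infty$. We can therefore choose $L=L_N$ with
\[
N^{1/(8d^2)}\le L\le N^{1/(4d^2)},\qquad v(L)\log N\to0 .
\]
Write $v=v(L)$, $\Lambda=\Lambda_L$ and $\delta=N^{-1/(2d)}$. Lemma~\ref{lem:charts} provides maps $\varphi_j:\Lambda\to\Sp^d$ with disjoint images $B_j$. They send Lebesgue measure to $N\br|_{B_j}$ and are nearly similarities of ratio $\ell_j$. The complement $K$ of the blocks $B_j$ has $\br$-mass $\lambda\asymp(\log N)^{-2}$. Let $\rho_K=\lambda^{-1}\br\,1_K$.

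Take independent samples $\omega_j$ of $P^\Lambda$, and define
\[
\xi_j=(\varphi_j)_*(\omega_j-\dd z|_\Lambda),\qquad\xi=\sum_j\xi_j,\qquad q=\xi(\Sp^d),\qquad n=\lambda N-q .
\]
The blocks contain $N-n$ points. The measures $\xi_j$ are independent and centred, and $\E q^2\le Nv$. Thus the event $A=\{n\ge0\}$ satisfies $\PP(A^c)\le v/(\lambda^2N)$. Condition on $A$, and add $n$ independent points with density $\rho_K$. Let $\nu_N$ be the law of the resulting $N$ points in random order.

\emph{Local statistics.} Fix $r$. For all frames outside a set of measure $o(1)$, the set $\theta_e^{-1}B_r$ lies in a single block $B_j$. There $\theta_e\circ\varphi_j$ is uniformly $o(1)$-close to a Euclidean isometry. Since $P$ is stationary and isotropic and $\PP(A)\to1$, we obtain \eqref{eq:trial}.

\emph{Entropy.} Let $p$ be the product of the block densities $\dd P^\Lambda/\dd\Pi^\Lambda$, and let $\pi$ be the Poisson distribution with mean $\lambda N$. The density of $\nu_N$ with respect to $\Pi_N$ is $p/(\PP(A)\pi(n))$ on configurations of $N$ points. There are at most $N/L^d$ blocks, and $t\log t\ge-1$. Hence
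\[
\E[1_A\log p]\le\E\log p+1\le N\mathsf h(P)+1 .
\]
On $A$, Stirling's formula gives $-\log\pi(n)\le q^2/(\lambda N)+C\log N$. It follows that
\[
\cH(\nu_N|\br^{\otimes N})\le N\mathsf h(P)+o(N).
\]

\emph{Energy.} Let $V=W\star\rho_K$. On $A$, the conditional expectation of $2\cE_N$ given the blocks equals
\begin{align*}
Y&=\iint_{\neq}W\dd(\xi-q\rho_K)^{\otimes2}-n\int V\rho_K\\
&=\iint_{\neq}W\dd\xi\dd\xi-2q\int V\dd\xi+(q^2-n)\int V\rho_K .
\end{align*}
This formula defines $Y$ on $A^c$ as well. We first bound its unconditional expectation.

Distinct blocks contribute nothing to the first term on the last line, because the $\xi_j$ are independent and centred. Within a block,
\[
W(\varphi_j(z),\varphi_j(z'))=-\log|z-z'|-\log\ell_j+O(\delta).
\]
Also $\E\iint_{\neq}\dd\xi_j\dd\xi_j=L^d(v-1)$ and $\E(\omega_j(\Lambda)+L^d)^2\le CL^{2d}$. Lemma~\ref{lem:block} then gives
\[
\E\iint_{\neq}W\dd\xi_j\dd\xi_j\le L^d\big(2\cW(P)+o(1)+(1-v)\log\ell_j+C\delta L^d\big).
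\]
The quantities $v\log N$, $\lambda\log N$ and $\delta L^d$ all tend to zero. Summing over $j$, we obtain
\begin{equation}\label{eq:Y}
\E\iint_{\neq}W\dd\xi\dd\xi\le N\Big(2\cW(P)-\frac1d\int\br\log(N\br)+o(1)\Big).
\end{equation}

Since $\rho_K\le C/\lambda$, we have $\|V\|_\infty\le C\log(1/\lambda)$ and $|V(x)-V(y)|\le C\lambda^{-1}|x-y|^{1/2}$. On each block, write $V$ as a constant plus its oscillation. This gives
\[
\E\Big(\int V\dd\xi\Big)^2\le CN\big(v\log^2(1/\lambda)+\lambda^{-2}L^{d+1}N^{-1/d}\big)=o(N).
\]
As $\E q^2\le Nv$ and $\E n=\lambda N$, the last two terms of $Y$ have expectation $o(N)$. So $\E Y$ satisfies the bound \eqref{eq:Y}.

It remains to remove $A^c$, on which $q/\lambda>N$. There $\xi-q\rho_K$ is a neutral measure. It consists of at most $2q/\lambda$ points and a nonnegative background bounded by $Cq/\lambda$. By \eqref{eq:lower} and $V\ge-\log2$,
\[
Y\ge-C\frac q\lambda\log\frac q\lambda\ge-C\frac{q^2}{\lambda^2}\,\frac{\log N}N\qquad\text{on }A^c .
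\]
Hence $\E[Y1_A]\le\E Y+C(\log N)^4$. Dividing by $\PP(A)=1-O((\log N)^4/N)$ shows that $2\E_{\nu_N}\cE_N$ also satisfies \eqref{eq:Y}. Together with the entropy bound, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The minimum.} Averaging $P\in\mathcal S$ over the orthogonal group preserves $\cW$ and does not increase $\mathsf h$. So $f_d(\Gamma)$ is also the infimum over isotropic processes. It is finite. Indeed, place one uniform point in each cell of a randomly shifted unit lattice. This process has $\mathsf h\le1$, $\alpha_P\le\dd z$ and $s_t=O(t^{-2})$.

By Lemma~\ref{lem:limsup} and \eqref{eq:gibbs}, $\limsup\cF^N(\Q_N)\le f_d(\Gamma)$. Lemma~\ref{lem:liminf}, applied to $\Q_N$, gives the opposite inequality. This proves \eqref{eq:expansion}. It also shows that, in every subsequential limit, almost every $P_x$ is an isotropic minimiser. In particular, such minimisers exist.

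\emph{Uniqueness among isotropic processes.} Let $P$ be an isotropic minimiser, and let $\nu_N$ be given by Lemma~\ref{lem:limsup}. By \eqref{eq:gibbs}, $\cH(\nu_N|\Q_N)=o(N)$. For bounded continuous local $F$, put
\[
G(\omega)=\int F(\theta_e\omega)\dd\mathsf m(e).
\]
Moving one particle affects only frames within distance $O(N^{-1/d})$ of its old or new position. It therefore changes $G$ by at most $C_F/N$. Remark~\ref{rem:log} and \eqref{eq:conc} give
\[
|\E_{\nu_N}G-\E_{\Q_N}G|\le C_F\sqrt{\cH(\nu_N|\Q_N)/N}\longrightarrow0 .
\]
By \eqref{eq:trial}, $\E_PF=\lim\E_{\Q_N}G$, and the right-hand side does not depend on $P$. So there is exactly one isotropic minimiser, which we call $P_\Gamma$.

\emph{Parts (b) and (c).} Every subsequential limit in Lemma~\ref{lem:liminf} equals $\br\otimes P_\Gamma$. The mean of the integral in (b) therefore tends to zero, and the first bound in \eqref{eq:conc} gives the stated estimate. If $\br$ is uniform, then $\Q_N$ is invariant under the orthogonal group. The law of $\theta_e\omega$ then does not depend on $e$, which proves (c).

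\emph{Mixing.} Take $\br$ uniform. Let $F$ be bounded, continuous and determined by the points in $B_r$. For $\psi\in C_c(\R^d)$, set $G(\omega)=\int\psi(z)F(\tau_z\omega)\dd z$, where $\tau_z$ moves $z$ to the origin. Removing a point at $y$ changes $G$ by at most $2\|F\|_\infty(|\psi|*1_{B_r})(y)$. In \eqref{eq:poinc}, bound $\Var_i$ by the conditional mean square of the change caused by removing $x_i$. Passing to the limit with (c), we get
\[
\Var_{P_\Gamma}G\le4\|F\|_\infty^2\,\big\||\psi|*1_{B_r}\big\|_{L^2}^2\le C_F\|\psi\|_{L^2}^2 .
\]
The spectral measure of the stationary field $F\circ\tau_z$ thus has a bounded density. This density is also integrable. By the Plancherel and Riemann--Lebesgue theorems, the covariance is in $L^2$ and tends to zero at infinity. Polarisation and the density of such functions $F$ in $L^2(P_\Gamma)$ show that $P_\Gamma$ is mixing.

\emph{The rest of (a).} Let $P$ be any minimiser in $\mathcal S$. Its average over the orthogonal group is an isotropic minimiser, so it equals $P_\Gamma$. Since $P_\Gamma$ is ergodic, it is an extreme stationary law. Almost every rotation of $P$ therefore equals $P_\Gamma$, and so $P=P_\Gamma$.

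The function $f_d$ is concave, and $\cW(P_\Gamma)$ is a supergradient at $\Gamma$. Let $\Gamma_n\to\Gamma$ in $(0,2)$. The energies $\cW(P_{\Gamma_n})$ are bounded, so local counts have bounded second moments and the sequence $P_{\Gamma_n}$ is relatively compact in $\mathcal S$. Both $\mathsf h$ and $\cW$ are lower semicontinuous, and $f_d(\Gamma_n)\to f_d(\Gamma)$. Hence every limit point is $P_\Gamma$, and $\cW(P_{\Gamma_n})\to\cW(P_\Gamma)$. A concave function with a continuous supergradient is $C^1$.

\emph{Part (d).} Extend $u$ to $\R^{d+1}$ by multiplying it by a smooth cutoff in the last variable, equal to one near $0$. For fixed $L$ and large $N$, the sum $\sum_iu(\theta_ex_i/L)$ is a linear statistic of a rescaled and rotated copy of this extension. Theorem~\ref{thm:fluct}, with $D=d+1$, bounds its variance independently of $N$ and $L$. By (c), the bound passes to $P_\Gamma$.

Let $\sigma$ be the spectral measure of $C_{P_\Gamma}$. Choosing $u$ with $|\hat u|\ge1$ on $B_1$ gives $\sigma(B_r)\le Cr^{2d}$. For $d\ge2$, this and \eqref{eq:spectral} at $t=1$ imply that $\int|k|^{-d-1}\dd\sigma<\infty$. The bound \eqref{eq:v} then gives $v(L)\le C/L$.
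\end{proof}

\appendix
\section{Estimates for the repulsive log gas}

We collect here three estimates used above. The first verifies Assumption~\ref{ass}.

\begin{lemma}\label{lem:hyp}
Let $w=|x-y|^\Gamma$ on $\R^D$, with $0<\Gamma\le2$. The form $\langle\cdot,\cdot\rangle$ is hyperbolic on signed measures whose total variation has a finite moment of order $\Gamma$. If $\Gamma<2$, then every $f\in C_c^\infty(\R^D)$ equals $w_m$ for such a measure $m$, with
\[
0\le-\langle m,m\rangle\le\frac{C_D}{\Gamma(2-\Gamma)}\|f\|^2_{\dot H^{(D+\Gamma)/2}} .
\]
\end{lemma}

\begin{proof}
Let $m$ have total mass zero. For $\Gamma=2$, we have $\langle m,m\rangle=-2|\int x\dd m|^2\le0$. For $\Gamma<2$, scaling gives
\[
|z|^\Gamma=\frac1A\int\frac{1-\cos(k\cdot z)}{|k|^{D+\Gamma}}\dd k,\qquad A=\int\frac{1-\cos k_1}{|k|^{D+\Gamma}}\dd k\le\frac{C_D}{\Gamma(2-\Gamma)} .
\]
By Fubini's theorem,
\[
w_m(x)=-\frac1A\int\frac{\operatorname{Re}(e^{ik\cdot x}\hat m(k))}{|k|^{D+\Gamma}}\dd k,\qquad\langle m,m\rangle=-\frac1A\int\frac{|\hat m(k)|^2}{|k|^{D+\Gamma}}\dd k\le0 .
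\]
Suppose that hyperbolicity fails for a pair $a,b$. Then the form is positive definite on their two-dimensional span. This span contains a nonzero measure of total mass zero, which is a contradiction.

For the last claim, take $m=-A(2\pi)^{-D}(-\Delta)^{(D+\Gamma)/2}f$. This function is smooth, has integral zero, and is $O(|x|^{-2D-\Gamma})$ at infinity. The two formulas above give $w_m=f$ and the stated bound.
\end{proof}

\begin{lemma}\label{lem:block}
Let $P\in\mathcal S$ be isotropic with $\cW(P)<\infty$, and let $v(L)=L^{-d}\Var_P\omega(\Lambda_L)$. Then $\int_1^\infty v(L)\dd L/L<\infty$, and
\[
\limsup_{L\to\infty}\frac1{L^d}\,\E_P\iint_{\Lambda_L^2,\,\neq}-\log|z-z'|\dd(\omega-\dd z)^{\otimes2}\le2\cW(P).
\]
\end{lemma}

\begin{proof}
With $s_t$ as in \eqref{eq:st}, put $\bar s(t)=t^{-1}\int_0^ts_r\dd r$. The function $s_t$ is bounded on $(0,1]$, and $\int_1^\infty s_t\dd t/t<\infty$. Hence $\bar s$ is bounded, $\bar s(t)\to0$ as $t\to\infty$, and $\int_1^\infty\bar s(t)\dd t/t<\infty$.

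Let $\sigma\ge0$ be the spectral measure of $C_P$, so that $\int\phi\dd C_P=\int\hat\phi\dd\sigma$. The Fourier transform of $\kappa|_{\R^d}$ is nonnegative, and it is positive near $0$. Therefore
\begin{equation}\label{eq:spectral}
\int t^d(1+t|k|)^{-d-1}\dd\sigma(k)\le C\bar s(t).
\end{equation}
Call a continuous, compactly supported function $\phi$ \emph{admissible} if $|\hat\phi(k)|\le C(1+|k|)^{-d-1}$. For such $\phi$, \eqref{eq:spectral} gives $|\int\phi(z/t)\dd C_P|\le C_\phi\bar s(t)$.

Let $\gamma$ be the spherical average of $\prod_i(1-|z_i|)_+$. By stationarity and isotropy, for radial $\phi$,
\[
\frac1{L^d}\,\E_P\iint_{\Lambda_L^2}\phi(z-z')\dd(\omega-\dd z)^{\otimes2}=\int\phi(z)\gamma(z/L)\dd C_P(z).
\]
The function $\hat\gamma$ is the spherical average of $\prod_i\big(\sin(k_i/2)/(k_i/2)\big)^2$. On the sphere of radius $r$, the factor with the largest $|k_i|$ is $O(r^{-2})$, and the others are integrable in the remaining $d-1$ variables. So $\gamma$ is admissible, and so is its product with any smooth function. In particular,
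\begin{equation}\label{eq:v}
v(L)\le C\int L^d(1+L|k|)^{-d-1}\dd\sigma(k)\le C\bar s(L),
\end{equation}
which proves the first claim.

Now apply \eqref{eq:split} with $\ell=L$. The normalised expectation in the statement equals
\begin{multline*}
2\cW_L(P)+\int_0^L\!\int\kappa(z/t)\big(\gamma(z/L)-1\big)\dd C_P\,\frac{\dd t}t\\
+\int(R\gamma)(z/L)\dd C_P-v(L)(\log L+c_\kappa).
\end{multline*}
The first term is at most $2\cW(P)$. The third is $O(\bar s(L))$, and the fourth is nonpositive for large $L$. For the second, note that $\gamma(z)=1+\sum_{j=1}^dc_j|z|^j$ on $B_1$, and that each function $|z|^j\kappa(z)$ with $j\ge1$ is admissible. The inner integral is thus $O(t\bar s(t)/L)$ for $t\le L$. So the second term is $O(L^{-1}\int_0^L\bar s)=o(1)$.
\end{proof}

\begin{lemma}\label{lem:charts}
Let $\br$ be positive and $C^1$ on $\Sp^d$. Let $\delta=N^{-1/(2d)}$ and $1\le L\le N^{1/(4d^2)}$. For large $N$ there are injective $C^1$ maps $\varphi_j:\Lambda_L\to\Sp^d$, with disjoint images $B_j$, that have the following properties.
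\begin{enumerate}
\item Each $\varphi_j$ sends Lebesgue measure to $N\br|_{B_j}$.
\item We have $D\varphi_j=\ell_j(O_j+O(\delta))$, where $O_j$ is a linear isometry and $\ell_j=(N\br(y_j))^{-1/d}$ for a point $y_j$ within distance $C\delta$ of $B_j$.
\item The complement of $\bigcup_jB_j$ has $\br$-mass between $(\log N)^{-2}$ and $2(\log N)^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide the faces of $[-1,1]^{d+1}$ into cubes of side comparable to $\delta$, and project them radially onto $\Sp^d$. In each resulting cell choose a frame $e$. On a ball of radius $C\delta N^{1/d}$, the image of $N\br$ under $\theta_e$ has a density $J$ with $J=1+O(\delta)$ and $|\nabla J|\le CN^{-1/d}$. The map
\[
S(z)=\Big(\int_0^{z_1}J(r,z_2,\dots,z_d)\dd r,\ z_2,\dots,z_d\Big)
\]
has Jacobian $J$ and satisfies $DS=I+O(\delta)$. Hence $\varphi=\theta_e^{-1}\circ S^{-1}$ satisfies (1) and (2).

Tile $\R^d$ by cubes of side $L$, and keep those whose image under $\varphi$ lies in the cell. The preimage of the cell is a uniformly bi-Lipschitz image of a cube of side $\delta N^{1/d}$. The fraction of mass lost is therefore $O(L/(\delta N^{1/d}))=O(N^{-1/(4d)})$. Each block has $\br$-mass $L^d/N$, which is $o((\log N)^{-2})$. Discarding blocks one at a time gives (3).
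\end{proof}

\end{document}
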